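\documentclass[twoside,11pt]{article}

\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\SB}{\mathsf{B}}
\newcommand{\ST}{\mathsf{T}}
\newcommand{\SL}{\mathsf{L}}
\newcommand{\SI}{\mathsf{I}}
\newcommand{\SP}{\mathsf{P}}
\newcommand{\SQ}{\mathsf{Q}}
\newcommand{\SU}{\mathsf{U}}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
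\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}

\begin{document}

\title{\bf Hypocoercivity of Linear Kinetic Equations\\ with General Confining Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask for which confining potentials the relaxation, Fokker-Planck and linearized Boltzmann equations decay exponentially in $L^2$. Convergence to a finite dimensional space of macroscopic modes is proved with no condition on the derivatives of the potential. Exponential rates are obtained under conditions on first derivatives only, which cover all convex potentials and the class treated by Carrapatoso, Dolbeault, H\'erau, Mischler, Mouhot and Schmeiser. The Poincar\'e inequality is necessary but not sufficient: in dimension $d\geq2$, every potential has smooth, uniformly small perturbations for which exponential decay fails. Our examples also disprove the Helffer-Nier conjecture for general smooth potentials, in every dimension. For the relaxation operator we find a necessary and sufficient condition, and we show that for $d\geq 3$ no such condition can be common to the three models.
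\end{abstract}

{\small {\it Keywords:} Hypocoercivity; confining potential; Boltzmann equation; Korn inequality; Helffer-Nier conjecture}

\tableofcontents

\section{Introduction}

\noindent{\it 1.1 Problems.} This paper is concerned with the equation
\begin{equation}\label{eq}
\pa_t h+\ST h=\SL h,\qquad \ST=\xi\cdot\na_x-\na_xV\cdot\na_\xi,
\end{equation}
for $h=h(t,x,\xi)$, $t>0$, $x,\xi\in\R^d$. The collision operator $\SL$ acts in $\xi$ and has a nontrivial kernel. Throughout, the potential satisfies
\begin{equation}\label{V}
V\in C^2(\R^d),\qquad \inf V>-\infty,\qquad \int_{\R^d}e^{-V}dx=1.
\end{equation}
Put $\rho=e^{-V}$, $M=(2\pi)^{-d/2}e^{-|\xi|^2/2}$ and $d\mu=\rho M\,dxd\xi$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. The distribution function is $\rho M(1+h)$, and the unknown used in \cite{Duan} is $u=(\rho M)^{1/2}h$.

Write $\SB=\SL-\ST$, and let $\Pi$ be the orthogonal projection onto the undamped modes, which are described in 1.4. We want to know for which $V$ there are $C,\la>0$ such that
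\begin{equation}\label{E}
\|e^{t\SB}(h_0-\Pi h_0)\|\leq Ce^{-\la t}\|h_0-\Pi h_0\|,\qquad t\geq0,\ h_0\in L^2(\mu).\tag{E}
\end{equation}
The natural guess is that \eqref{E} is equivalent to the Poincar\'e inequality
\begin{equation}\label{P}
\Big\|f-\int f\rho\,dx\Big\|\leq C\|\na f\|,\qquad f\in C_c^\infty(\R^d_x).\tag{P}
\end{equation}
We prove this for a large class of potentials and disprove it in general.

\bigskip

\noindent{\it 1.2 Literature.} Duan \cite{Duan} obtained exponential decay in a weighted $H^1$ norm for the three models below. For the relaxation and Boltzmann operators the potential was harmonic, and $d\geq3$ in the latter case. Duan-Li \cite{DL} treated further potentials. The most general result that we know for the Boltzmann operator is due to Carrapatoso, Dolbeault, H\'erau, Mischler, Mouhot and Schmeiser \cite{CDHMMS}, and rests on the Korn inequalities of \cite{CDHMM}. They classified the undamped modes and proved \eqref{E}, with constructive constants, under \eqref{P}, some moment bounds and
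\begin{equation}\label{H4}
|\na^2V|\leq\eps|\na V|^2+C_\eps\qquad\text{for every }\eps>0.
\end{equation}
He-Ji-Li \cite{HJL} study a different linearization, with $e^{-V}\SL$ in place of $\SL$, and obtain algebraic rates. When only mass is conserved, see \cite{Her,Vi,DMS}, and also \cite{CLW,FLL}, where lower bounds on the Hessian are exploited for the Fokker-Planck equation. These works all place conditions on $\na^2V$.

A related question is Conjecture 1.2 of Helffer-Nier \cite{HN}. It asserts that the kinetic Fokker-Planck operator has compact resolvent if and only if the Witten Laplacian $-\De+\frac14|\na V|^2-\frac12\De V$ does. The ``only if'' part is proved in \cite{HN}. The converse is known under additional conditions on $V$; see \cite{HN,Li,BS} and the recent account in \cite{ABL}.

\bigskip

\noindent{\it 1.3 Notations.} The inner products of $L^2(\mu)$ and $L^2(Md\xi)$ are $(\cdot,\cdot)$ and $\lag\cdot,\cdot\rag$, and $|\cdot|_2$ is the norm of the latter space. We set $\|h\|_R=\|\mathbf 1_{\{|x|<R\}}h\|$. On functions of $x$ we write $\na=\na_x$, and $\na^sb$ is the symmetric part of $\na b$. The orthogonal projection of $L^2(Md\xi)$ onto $\ker\SL$ is $\SP$, and $h^\perp=\{\SI-\SP\}h$. The closed quadratic form of $-\SL$ is $\CE$, and
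\[
\CD(h)=\int\CE(h(x,\cdot))\,\rho\,dx .
\]
The flow $(X_t,\Xi_t)$ of the Hamiltonian $H=\frac12|\xi|^2+V$ is global by \eqref{V}, is $C^1$, and preserves $\mu$. Positive constants $C$ and $\la$ may change from line to line.

\bigskip

\noindent{\it 1.4 Models.} We keep the three operators of \cite{Duan}.

\medskip
\noindent\underline{Model 1.} The relaxation operator $\SL h=\lag1,h\rag-h$.

\medskip
\noindent\underline{Model 2.} The Fokker-Planck operator $\SL h=\De_\xi h-\xi\cdot\na_\xi h$.

\medskip
\noindent\underline{Model 3.} The linearized Boltzmann operator $\SL h=M^{-1}[\SQ(M,Mh)+\SQ(Mh,M)]$, where $d\geq2$ and $\SQ$ is the hard-sphere collision operator.

\medskip
For Models 1 and 2, $\ker\SL$ consists of the constants. For Model 3 it is spanned by $1,\xi,|\xi|^2$, and $\SL=-\nu+\mathsf K$, where $\nu(\xi)$ is smooth and comparable to $1+|\xi|$, and $\mathsf K$ is bounded. In each case $\SL$ is self-adjoint and commutes with $\xi\mapsto-\xi$. Its domain contains the polynomials, and $|\SL\varphi|_2\leq C\|\varphi\|_{C^2}$ for smooth $\varphi$ with bounded derivatives. Moreover,
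\begin{equation}\label{L}
\CE(\varphi)\geq\la|\varphi^\perp|_2^2,\qquad
\CE(w\varphi)\leq C\|w\|_{W^{1,\infty}}^2\big(\CE(\varphi)+|\varphi|_2^2\big).
\end{equation}
For Model 3 see \cite{CIP,Mo}; the second bound holds there because $\CE(\varphi)+|\varphi|_2^2$ is comparable to $\lag\nu\varphi,\varphi\rag$.

Let $\CN$ be the space of constants for Models 1 and 2. For Model 3 let
\[
\CN={\rm span}\{1,\ x_i,\ \xi_i,\ x\cdot\xi,\ x_i\xi_j-x_j\xi_i,\ |x|^2,\ H\}.
\]
Let $\CS$ be the largest subspace of $\CN\cap L^2(\mu)$ that $\ST$ maps into itself, and let $\Pi$ be the orthogonal projection onto $\CS$. These are the special macroscopic modes of \cite{CDHMMS}. For $V=\frac12|x|^2+{\rm const}$ one has $\CS=\CN$, and $\Pi h_0=0$ is the condition imposed on the data in \cite{Duan}.

\bigskip

\noindent{\it 1.5 Main results.} The first theorem needs nothing beyond \eqref{V}.

\begin{theorem}[case of arbitrary force]\label{thm1}
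Consider any of the three models. For every $h_0\in L^2(\mu)$,
\[
\lim_{t\to\infty}\big\|e^{t\SB}h_0-e^{-t\ST}\Pi h_0\big\|_{L^1(\mu)}=0.
\]
Moreover, \eqref{E} implies \eqref{P}.
\end{theorem}

\begin{theorem}[case of confining force]\label{thm2}
Consider any of the three models.

\medskip
\noindent Case (A). Suppose that
\[
\liminf_{|x|\to\infty}\frac{V(x)}{|x|}>0,\qquad \liminf_{|x|\to\infty}\frac{x\cdot\na V(x)}{V(x)}>0.
\]
Then \eqref{E} holds. In particular, \eqref{E} holds for every convex $V$ satisfying \eqref{V}.

\medskip
\noindent Case (B). Suppose that there is $m\in C^1(\R^d)$, $m\geq1$, such that
\begin{gather*}
|\na V|\leq Cm,\qquad |\na m|\leq\eps m^2+C_\eps\ \ \text{for every }\eps>0,\\
\|mf\|\leq C(\|\na f\|+\|f\|)\ \ \text{for all }f\in C_c^1(\R^d).
\end{gather*}
Then \eqref{E} is equivalent to \eqref{P}.
\end{theorem}

\begin{remark}\label{rem1}\rm
Condition \eqref{H4} implies (B) with $m=(1+|\na V|^2)^{1/2}$, by the identity
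\[
\int f^2(|\na V|^2-\De V)\rho\,dx=2\int f\na f\cdot\na V\rho\,dx .
\]
It also gives $\De\rho\geq-C\rho$, so an integrable $\rho$ is bounded. Thus (B) contains the potentials of \cite{CDHMMS}. It also contains all Lipschitz potentials ($m=1$), and it is preserved on adding a bounded $W$ with $|\na W|\leq Cm$. Condition (A) holds for $V=|x|^2+x_1^4x_2^2+{\rm const}$, which violates \eqref{H4} and has a Hessian that is not bounded below.
\end{remark}

For Model 1 the problem has a complete answer in terms of the Hamiltonian flow. For a Borel set $A\subset\R^d$ put $\rho(A)=\int_A\rho\,dx$ and
\[
J(A)=\int_0^1\mu\{(x,\xi):x\in A,\ X_t(x,\xi)\notin A\}\,dt.
\]

\begin{theorem}[criterion for the relaxation model]\label{thm3}
For Model 1, \eqref{E} holds if and only if there is $\la>0$ such that $J(A)\geq\la\rho(A)\rho(A^c)$ for all Borel sets $A$.
\end{theorem}

\begin{theorem}[counterexamples]\label{thm4}
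\hfill

\noindent{\rm(i)} Let $d\geq2$ and $\de>0$, and let $V_0$ satisfy \eqref{V}. There is $W\in C^\infty(\R^d)$ with $|W|\leq\de$ and $W\to0$ at infinity such that, for $V=V_0+W+{\rm const}$ and each of the three models, \eqref{E} fails and $\SB$ does not have compact resolvent.

\medskip
\noindent{\rm(ii)} Let $d=1$. There is a smooth $V$ such that $H^1(\rho)$ embeds compactly in $L^2(\rho)$ while, for Models 1 and 2, \eqref{E} fails and $\SB$ does not have compact resolvent.

\medskip
\noindent{\rm(iii)} Let $d\geq3$. There is a smooth $V$ such that \eqref{E} holds for Models 1 and 2 and fails for Model 3.
\end{theorem}

By (i), no nonempty class of potentials that is stable under bounded perturbations can guarantee \eqref{E} for $d\geq2$. This rules out the Poincar\'e, Cheeger and logarithmic Sobolev inequalities as sufficient conditions.

The Witten Laplacian has compact resolvent exactly when $H^1(\rho)$ embeds compactly in $L^2(\rho)$. This property holds for the harmonic potential and survives bounded perturbations. Hence (i) with $V_0$ harmonic, together with (ii), disproves the Helffer-Nier conjecture for smooth potentials in every dimension. Nothing is claimed about its restriction to polynomial potentials.

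\begin{remark}\rm
Our results have three limitations. For Models 2 and 3 we do not obtain a necessary and sufficient condition valid for every $V$. The constants in Theorem \ref{thm2} come from a compactness argument and, unlike those of \cite{CDHMMS}, are not explicit. Finally, as in \cite{DMS,CDHMMS}, decay is measured in $L^2$ and not in the $H^1$ norm of \cite{Duan}.
\end{remark}

\noindent{\it 1.6 Strategy of proof.} We separate bounded regions of space from infinity.

\begin{itemize}
\item[\underline{Step 1}.] On a ball, the moment equations form an elliptic system in $(t,x)$ for $\SP h$. A compactness argument, of the type used in \cite{Guo,HL}, gives a local estimate for every $V$.
\item[\underline{Step 2}.] It then suffices to control $h$ up to a local term, so the undamped modes play no further role. Under (A) we use a bounded version of the virial $x\cdot\xi$, which is familiar from Lyapunov functions for Langevin dynamics \cite{MSH}. Under (B) we use the three-term interaction functional of \cite{Duan} in a negative norm, as in \cite{CDHMMS}. Our norm is built from flat Laplacians on small balls, which avoids second derivatives of $V$.
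\item[\underline{Step 3}.] For the counterexamples we construct almost stationary states that escape to infinity. In (i), a weak oscillating potential turns particles so often that they hardly move. The mechanism is the stochastic acceleration of Kesten-Papanicolaou \cite{KP}.
\end{itemize}

\section{Arbitrary potentials}

This section proves Theorem \ref{thm1} and the local estimate used later.

\bigskip

\noindent{\it 2.1 The semigroup.} Let $\SB$ be the closure of $\SL-\ST$ on $C_c^\infty(\R^{2d})$. It generates a contraction semigroup on $L^2(\mu)$. For Model 2 this is proved in \cite{CG} for locally Lipschitz $V$ bounded below. For Models 1 and 3, write $\SL=-\nu+\mathsf K$ with $\mathsf K$ bounded. The explicit semigroup of $-\ST-\nu$ preserves $C_c^1$, so $C_c^1$, and hence $C_c^\infty$, is a core. Adding $\mathsf K$ gives a generator, which is dissipative.

By the reflection $\xi\mapsto-\xi$, the closure of $\SL+\ST$ is also maximal dissipative, so it equals $\SB^*$. Testing against $C_c^\infty$ therefore gives the following criterion. If $h\in C^1\cap L^2(\mu)$, $h(x,\cdot)$ lies in the domain of $\SL$ for each $x$, and $\SL h,\ST h\in L^2(\mu)$, then
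\[
h\in D(\SB)\cap D(\SB^*),\qquad \SB h=\SL h-\ST h,\qquad \SB^*h=\SL h+\ST h.
\]

The identity $(\SB h,h)=-\CD(h)$ extends from the core to $D(\SB)$ because $\CD$ is closed. By density, every solution $h(t)=e^{t\SB}h_0$ satisfies
\begin{equation}\label{energy}
\|h(t)\|^2+2\int_0^t\CD(h(s))\,ds=\|h_0\|^2.
\end{equation}
Let $p(\xi)$ be a polynomial. Testing with $p(\xi)\zeta(x)e^{V(x)}\in D(\SB^*)$, $\zeta\in C_c^\infty$, gives
\begin{equation}\label{moment}
\pa_t\lag p,h\rag+\na\cdot\lag\xi p,h\rag+\na V\cdot\lag\na_\xi p-\xi p,h\rag=\lag\SL p,h\rag
\end{equation}
in the sense of distributions.

\bigskip

\noindent{\it 2.2 Macroscopic modes.} The next computation goes back to Boltzmann; see \cite{CDHMMS}. We repeat it because no moments of $\rho$ are assumed here.

\begin{lemma}\label{lem.modes}
One has $h_0\in\CS$ if and only if $\int_0^\infty\CD(e^{t\SB}h_0)dt=0$. The semigroup commutes with $\Pi$ and equals $e^{-t\ST}$ on $\CS$.
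\end{lemma}

\begin{proof}
On $\CS$ we have $\SL=0$, $\SB=-\ST$ and $\SB^*=\ST$. Hence $\CS$ and $\CS^\perp$ are invariant, and the dissipation vanishes on $\CS$.

Let $\CS'$ be the set of data with zero total dissipation. By \eqref{energy} it is a closed invariant subspace. Take a solution in $\CS'$ and mollify it in time. Then $h=\SP h=\alpha+b\cdot\xi+c|\xi|^2$, with $b=c=0$ for Models 1 and 2, and $(\pa_t+\ST)h=0$ by \eqref{moment}. The terms of degree three, two and one in $\xi$ give
\[
\na c=0,\qquad \na^sb=-\pa_tc\,{\rm Id},\qquad \na(\alpha-2cV)=-\pa_tb.
\]
Thus $c=c(t)$ and $b=-c'x+A(t)x+\beta(t)$ with $A$ skew-symmetric. Since $\pa_tb$ is a gradient, $A'=0$, and
\[
h=2cH+\tfrac12c''|x|^2-c'x\cdot\xi+Ax\cdot\xi+\beta\cdot\xi-\beta'\cdot x+\alpha_0(t)\in\CN .
\]
As $\CN$ is finite dimensional, removing the mollification gives $\CS'\subset\CN$. A finite dimensional invariant subspace lies in $D(\SB)$ and is preserved by $\SB$, which equals $-\ST$ on $\CS'$. Hence $\CS'\subset\CS$.
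\end{proof}

\noindent{\it 2.3 Local estimate.}

\begin{lemma}\label{lem.local}
For all $R,\eps>0$ there are $C,\tau>0$ such that every solution with $\Pi h_0=0$ satisfies
\begin{equation}\label{local}
\int_1^2\|h(t)\|_R^2\,dt\leq\eps\|h_0\|^2+C\int_0^\tau\CD(h(t))\,dt.
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there are solutions $h_n$ with $\Pi h_n(0)=0$, $\|h_n(0)\|=1$ and
\[
\int_1^2\|h_n\|_R^2dt\geq\eps,\qquad\int_0^n\CD(h_n)dt\leq\frac1n.
\]
For each $\tau$, the map $h_0\mapsto\int_0^\tau\CD(e^{t\SB}h_0)dt$ is a bounded nonnegative quadratic form, so it is weakly lower semicontinuous. By Lemma \ref{lem.modes}, every weak limit point of $h_n(0)$ lies in $\CS\cap\CS^\perp=\{0\}$. Hence $h_n\rightharpoonup0$ in $L^2((0,3);L^2(\mu))$. By \eqref{L}, $h_n^\perp\to0$ strongly in this space.

Take $\zeta\in C_c^\infty((0,3)\times\R^d)$ equal to one for $1\leq t\leq2$, $|x|\leq R$, and put $g_n=\zeta\SP h_n$. A weakly null sequence in $L^2(\R^{1+d})$ with fixed compact support tends to zero in $H^{-1}$. Therefore, by \eqref{moment}, for each polynomial $p$,
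\begin{equation}\label{Hm1}
\lag p,g_n\rag\to0,\qquad \pa_t\lag p,g_n\rag+\na\cdot\lag\xi p,g_n\rag\to0\qquad\text{in }H^{-1}(\R^{1+d}).
\end{equation}
A product of nonzero polynomials is nonzero. By homogeneity and compactness of spheres,
\[
|(\omega+k\cdot\xi)\varphi|_2^2\geq\la(\omega^2+|k|^2)|\varphi|_2^2,\qquad(\omega,k)\in\R^{1+d},\ \varphi\in\ker\SL,
\]
and the same holds for complex $\varphi$. Apply this to the Fourier transform $\hat g_n(\omega,k)$, and let $p$ run through an orthonormal basis of the polynomials of degree at most three. Then \eqref{Hm1} gives
\[
\int|\hat g_n|_2^2\,d\omega dk\leq C\int\frac{|\hat g_n|_2^2+|(\omega+k\cdot\xi)\hat g_n|_2^2}{1+\omega^2+|k|^2}\,d\omega dk\to0.
\]
Thus $\int_1^2\|h_n\|_R^2dt\to0$, a contradiction.
\end{proof}

\noindent{\it 2.4 Proof of Theorem \ref{thm1}.} All the negative results for general $\SL$ come from the following observation.

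\begin{lemma}\label{lem.weyl}
Suppose that $h_n\in D(\SB)$, $\|h_n\|=1$, $h_n\rightharpoonup0$ and $\|\SB h_n\|\to0$. Then \eqref{E} fails and $\SB$ does not have compact resolvent.
\end{lemma}

\begin{proof}
We have $\|e^{t\SB}h_n-h_n\|\leq t\|\SB h_n\|\to0$, and $\Pi h_n\to0$ since $\dim\CS<\infty$. So $e^{t\SB}(\SI-\Pi)$ has norm one for every $t$. Also $(\SI-\SB)^{-1}h_n-h_n\to0$, which is impossible if $(\SI-\SB)^{-1}$ is compact.
\end{proof}

Let $\Pi h_0=0$. Apply \eqref{local} to the data $h(t)$. Since the total dissipation is finite and $\eps$ is arbitrary, $\int_{t+1}^{t+2}\|h\|_R^2ds\to0$ as $t\to\infty$. If $h_0\in D(\SB)$, then $h$ is Lipschitz in time, so $\|h(t)\|_R\to0$. By density this holds for all $h_0\in\CS^\perp$. The first assertion now follows from Lemma \ref{lem.modes} and
\[
\|h(t)\|_{L^1(\mu)}\leq\|h(t)\|_R+\rho(\{|x|\geq R\})^{1/2}\|h_0\|.
\]

If \eqref{P} fails, there are smooth functions $f_n(x)$ with mean zero, $\|f_n\|=1$ and $\|\na f_n\|\to0$. Their weak limit points are constants with mean zero, so $f_n\rightharpoonup0$. Since $\SB f_n=-\xi\cdot\na f_n\to0$, Lemma \ref{lem.weyl} shows that \eqref{E} fails. \qed

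\section{Confining potentials}

This section proves Theorem \ref{thm2}. For a linear or quadratic function $F$ of $h$, write $\dot F=\frac{d}{ds}F(h+s\SB h)|_{s=0}$.

\bigskip

\noindent{\it 3.1 Reduction to an estimate at infinity.}

\begin{proposition}\label{prop.red}
Suppose that there are $R>0$ and a bounded quadratic form $\CI$ on $L^2(\mu)$ such that
\begin{equation}\label{tail}
\dot\CI+\la\|h\|^2\leq C\big(\CD(h)+\|h\|_R^2\big),\qquad h\in C_c^\infty(\R^{2d}).
\end{equation}
Then \eqref{E} holds.
\end{proposition}

\begin{proof}
Both sides of \eqref{tail} are continuous in the graph norm, so it holds on $D(\SB)$. Let $h_0\in D(\SB)\cap\CS^\perp$, and let $N\geq2$ be an integer. Integrating \eqref{tail} and using \eqref{energy},
\[
\int_0^N\|h\|^2dt\leq C\|h_0\|^2+C\int_0^N\|h\|_R^2dt.
\]
Apply \eqref{local} to the data $h(j)$, $0\leq j\leq N-2$, and sum. Since $\|h(j)\|^2\leq\int_{j-1}^j\|h\|^2dt$ for $j\geq1$, we obtain
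\[
\int_0^N\|h\|_R^2dt\leq C_\eps\|h_0\|^2+\eps\int_0^N\|h\|^2dt .
\]
For small $\eps$ this gives $N\|h(N)\|^2\leq\int_0^N\|h\|^2dt\leq C\|h_0\|^2$, with $C$ independent of $N$. So $e^{N\SB}$ has norm at most $1/2$ on $\CS^\perp$ for large $N$, which proves \eqref{E}.
\end{proof}

\noindent{\it 3.2 Case when $V$ satisfies (A).} Here $\CI$ comes from a multiplication operator.

\begin{lemma}\label{lem.escape}
Let $w\in C^1(\R^{2d})$, with $w$ and $\na_\xi w$ bounded. Suppose that $-\ST w\geq q$ for a bounded function $q$, and that for some $R$,
\begin{equation}\label{escape}
\lag q(x,\cdot)\varphi,\varphi\rag\geq\la|\varphi|_2^2,\qquad|x|\geq R,\ \varphi\in\ker\SL.
\end{equation}
Then \eqref{E} holds.
\end{lemma}

\begin{proof}
Take $\CI=(wh,h)$. For $h\in C_c^\infty$, the Cauchy-Schwarz inequality for $\CD$ and \eqref{L} give
\[
\dot\CI=2(\SL h,wh)+((\ST w)h,h)\leq C\CD(h)+C\CD(h)^{1/2}\|h\|-(qh,h).
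\]
Since $q$ is bounded, \eqref{escape} gives
\[
(qh,h)\geq\la\|\SP h\|^2-C\|h\|_R^2-C\|h\|\|h^\perp\|.
\]
Now \eqref{tail} follows from \eqref{L} and Young's inequality.
\end{proof}

Assume (A). Put $V_1=1+V-\inf V$ and $H_1=V_1+\frac12|\xi|^2$. On all of $\R^d$ we have $|x|\leq CV_1$ and $x\cdot\na V\geq\la_0V_1-C_0$, with $\la_0,C_0>0$. Define
\[
w=\arctan\theta,\qquad\theta=\frac{x\cdot\xi}{H_1}.
\]
Then $|\theta|\leq C|\xi|$ and $|\na_\xi\theta|\leq3|x|/H_1\leq C$. Since $\ST H_1=0$,
\[
-\ST w=\frac{x\cdot\na V-|\xi|^2}{H_1(1+\theta^2)}\geq q:=\frac{\la_0V_1-C_0-|\xi|^2}{H_1(1+\theta^2)}.
\]
The function $q$ is bounded, and
\[
q\geq\frac{\la}{(1+|\xi|^2)^2}-\frac{C_0+|\xi|^2}{V_1}.
\]
As $V_1\to\infty$ and $\ker\SL$ is a finite dimensional space of polynomials, \eqref{escape} holds for large $R$. This proves \eqref{E}.

If $V$ is convex and $e^{-V}$ is integrable, then $V\geq\la|x|-C$ and $x\cdot\na V\geq V-V(0)$. So (A) holds.

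\bigskip

\noindent{\it 3.3 Case when $V$ satisfies (B).} By Theorem \ref{thm1} we only need to show that \eqref{P} implies \eqref{E}. Theorem \ref{thm.korn} in the appendix provides a function $0<\ell\leq1$ with $\ell|\na V|\leq C$, and a nonnegative symmetric bilinear form $Q$ with seminorm $\|\cdot\|_-$.

Write $\CO(g)$ for any expression $\na\cdot f_1+\ell^{-1}f_2$ with $\|f_1\|+\|f_2\|\leq C\|g\|$. By \eqref{Q1} and \eqref{Q2},
\begin{equation}\label{O}
\|\CO(g)\|_-\leq C\|g\|,\qquad|Q(\pa_i\CO(g),f)|\leq C\|g\|\|f\|.
\end{equation}
Let $h\in C_c^\infty(\R^{2d})$. As in \eqref{moment}, for every polynomial $p$,
\begin{equation}\label{split}
\lag p,\SB h\rag=\CO(h),\qquad\lag p,\SB h\rag=-\lag p,\ST\SP h\rag+\CO(h^\perp).
\end{equation}

\medskip
\noindent{\it Models 1 and 2.} Put $a=\lag1,h\rag$ and $b=\lag\xi,h\rag=\lag\xi,h^\perp\rag$. Then $\dot a=\CO(h)$ and $\dot b=-\na a+\CO(h^\perp)$. The form $\CI=Q(\na a,b)$ is bounded by \eqref{Q1}. By \eqref{O} and \eqref{K},
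\[
\dot\CI\leq-\|\na a\|_-^2+C\|h\|\|h^\perp\|\leq-\la\|a\|^2+C\|h\|_R^2+C\|h\|\|h^\perp\|,
\]
which gives \eqref{tail}.

\medskip
\noindent{\it Model 3.} Write $\SP h=a+b\cdot\xi+c(|\xi|^2-d)$, and put
\begin{align*}
\Ga_{ij}&=\lag\xi_i\xi_j-\de_{ij},h\rag=2c\de_{ij}+\lag\xi_i\xi_j-\de_{ij},h^\perp\rag,\\
\Lambda_i&=\lag(|\xi|^2-d-2)\xi_i,h\rag=\lag(|\xi|^2-d-2)\xi_i,h^\perp\rag.
\end{align*}
We have
\[
\ST\SP h=\xi\cdot\na a+\xi\cdot(\na^sb)\xi+(|\xi|^2-d)\,\xi\cdot\na c-b\cdot\na V-2c\,\xi\cdot\na V.
\]
Taking Gaussian moments in \eqref{split} gives $\dot a,\dot b,\dot c=\CO(h)$ and
\[
\left\{\begin{array}{l}
\dot\Lambda=-2(d+2)\na c+\CO(h^\perp),\\[1mm]
\dot\Ga=-2\na^sb+\CO(h^\perp),\\[1mm]
\dot b=-\na a-2\na c+2c\na V+\CO(h^\perp)=-\na a+\CO(c)+\CO(h^\perp).
\end{array}\right.
\]
The forms $\CI_1=Q(\na c,\Lambda)$, $\CI_2=Q(\na^sb,\Ga)$ and $\CI_3=Q(\na a,b)$ are bounded by \eqref{Q1}. Use \eqref{O} on the error terms and \eqref{K} on the three negative terms. This yields
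\begin{align*}
\dot\CI_1+\la\|c\|^2&\leq C\|h\|\|h^\perp\|+C\|h\|_R^2,\\
\dot\CI_2+\la\|b\|^2&\leq C\|h\|(\|c\|+\|h^\perp\|)+C\|h\|_R^2,\\
\dot\CI_3+\la\|a\|^2&\leq C\|h\|(\|b\|+\|c\|+\|h^\perp\|)+C\|h\|_R^2.
\end{align*}
Let $\CI=\CI_1+\kappa^2\CI_2+\kappa^3\CI_3$ with $0<\kappa<1$. By Young's inequality,
\[
C\kappa^2\|h\|\|c\|+C\kappa^3\|h\|\|b\|\leq\tfrac\la2\|c\|^2+\tfrac\la2\kappa^2\|b\|^2+C\kappa^4\|h\|^2 .
\]
Hence, with $\la$ and $C$ independent of $\kappa$,
\[
\dot\CI+\la\kappa^3\|\SP h\|^2\leq C\kappa^4\|h\|^2+C_\kappa\big(\|h^\perp\|^2+\|h\|_R^2\big).
\]
For small $\kappa$ this gives \eqref{tail}. Proposition \ref{prop.red} completes the proof of Theorem \ref{thm2}. \qed

\section{Relaxation model}

This section proves Theorem \ref{thm3}. We compare the equation with the unitary group $\SU_t=e^{-t\ST}$, in the spirit of \cite{Har}. Conductance bounds for the related Hamiltonian Monte Carlo chain appear in \cite{MPS}. For Model 1, $\SL h=-h^\perp$ and $\CD(h)=\|h^\perp\|^2$.

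\bigskip

\noindent{\it 4.1 Sufficiency.} Let $\pi$ be the law of $(x,X_t(x,\xi))$, where $(x,\xi)$ has law $\mu$ and $t$ is independent and uniform on $[0,1]$. Both marginals are $\rho$, and $J(A)=\pi(A\times A^c)$. The measure $\pi$ is symmetric, since the flow preserves $\mu$ and $X_{-t}(x,\xi)=X_t(x,-\xi)$.

Cheeger's inequality for reversible kernels \cite{LS} states that if $\pi(A\times A^c)\geq k\rho(A)\rho(A^c)$ for all $A$, then every $a\in L^2(\rho)$ with mean zero satisfies
\begin{equation}\label{cheeger}
\frac{k^2}{4}\|a\|^2\leq\iint|a(x)-a(x')|^2d\pi=\int_0^1\|\SU_ta-a\|^2dt.
\end{equation}

Let $h$ be a solution with mean zero, and put $\de^2=\int_0^2\|h^\perp\|^2dt$. Choose $s\in[0,1]$ with $\|h^\perp(s)\|\leq\de$, and let $a=\SP h(s)$. For $0\leq r\leq\frac12$, Duhamel's formula gives $\|h(s+r)-\SU_rh(s)\|\leq\de$. Hence
\[
\|\SU_ra-\SP h(s+r)\|\leq2\de+\|h^\perp(s+r)\|.
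\]
The reflection $\xi\mapsto-\xi$ fixes $a$ and $\SP h(s+r)$, and it turns $\SU_r$ into $\SU_{-r}$. So the same bound holds for $\SU_{-r}a$, and
\[
\|\SU_{2r}a-a\|=\|\SU_ra-\SU_{-r}a\|\leq4\de+2\|h^\perp(s+r)\|.
\]
By \eqref{cheeger}, $\|a\|\leq C\de$. With \eqref{energy} we obtain
\[
\|h(2)\|^2\leq\|h(s)\|^2\leq C\de^2\leq C\big(\|h_0\|^2-\|h(2)\|^2\big),
\]
which implies \eqref{E}.

\bigskip

\noindent{\it 4.2 Necessity.} Let $f=\mathbf1_A-\rho(A)$ and $\theta(t)=\|\SU_tf-f\|$. Then $\theta$ is even and subadditive, and $\int_0^1\theta^2dt=2J(A)$. Averaging $\theta(t)\leq\theta(s)+\theta(t-s)$ over $s\in[0,1]$ gives $\theta(t)\leq3\sqrt{2J(A)}$ for $t\in[0,1]$. Hence $\theta(t)\leq C(1+t)\sqrt{J(A)}$ for all $t\geq0$. Since $\SL f=0$,
\[
e^{t\SB}f-\SU_tf=\int_0^te^{(t-s)\SB}\SL(\SU_sf-f)\,ds.
\]
Therefore $\|e^{t\SB}f-f\|\leq C(1+t)^2\sqrt{J(A)}$. If \eqref{E} holds, fix $t$ such that $\|e^{t\SB}f\|\leq\frac12\|f\|$ for all $f$ with mean zero. Then $\rho(A)\rho(A^c)=\|f\|^2\leq CJ(A)$. \qed

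\section{Counterexamples}

This section proves Theorem \ref{thm4}.

\bigskip

\noindent{\it 5.1 Case of small perturbations, $d\geq2$.} The main point is that an arbitrarily weak periodic potential can suppress ballistic motion in a given direction.

\begin{lemma}\label{lem.cell}
For every $\eta>0$ there are smooth functions $W(y)$ and $\chi(y,\xi)$, $y,\xi\in\R^2$, which are periodic in $y$ with a common cell $Y$, such that $|W|\leq\eta$, $\chi$ has compact support in $\xi$, and
\begin{equation}\label{cell}
\frac1{|Y|}\int_Y\int_{\R^2}|\xi_1+\ST_W\chi|^2M\,d\xi dy\leq\eta^2,\qquad\ST_W=\xi\cdot\na_y-\na W\cdot\na_\xi.
\end{equation}
\end{lemma}

\begin{proof}
\noindent{\it Step 1. Reduction.} Let $(y(t),\xi(t))$ be the flow of $\ST_W$. As a function of the initial point, $\chi_0=\int_0^\tau(1-t/\tau)\xi_1(t)dt$ is smooth and periodic in $y$, and
\[
\xi_1+\ST_W\chi_0=Z_\tau:=\frac{y_1(\tau)-y_1(0)}{\tau}.
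\]
Multiplying $\chi_0$ by a cutoff function of the energy $\frac12|\xi|^2+W$ gives compact support in $\xi$. The resulting error in \eqref{cell} tends to zero as the cutoff is removed. So it suffices to find $W$ and $\tau$ for which the mean square of $Z_\tau$ is at most $\eta^2/2$.

\medskip
\noindent{\it Step 2. Random layers.} Fix a real $\si\in C_c^\infty(0,1)$, $|\si|\leq1$, such that $\hat\si(u)=\int\si(s)e^{{\rm i}us}ds$ has no real zero. To obtain one, multiply any nonzero bump function by $e^{\gamma s}$ and normalize. Its entire Fourier transform has countably many zeros, so all but countably many $\gamma$ will do. Define
\[
W(y)=\eps\sum_{k\in\Z}\si(y_2-k)\cos(y_1+\omega_k).
\]
Here $\omega_0,\dots,\omega_{N-1}$ are independent and uniform on $[0,2\pi)$, $N=\lceil\eps^{-3}\rceil$, and $\omega_{k+N}=\omega_k$. We claim that for each fixed initial point with $\xi_2\neq0$,
\begin{equation}\label{claim}
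\lim_{t\to\infty}\limsup_{\eps\to0}\E|Z_{t/\eps^2}|^2=0.
\end{equation}
The law of $W$ is invariant under translations by $\R\times\Z$. So the expected cell average of $|Z_\tau|^2$ equals its expected average over $y_1=0$, $0\leq y_2\leq1$. Also $|Z_\tau|^2\leq|\xi|^2+4\eps$. By Fatou's lemma, \eqref{claim} therefore gives $t$, $\eps\leq\eta$ and a choice of phases as required in Step 1.

\medskip
\noindent{\it Step 3. Crossing one layer.} Take $\xi_2>0$. The other case follows by reflection, which does not change $|\hat\si|$. On the lines $y_2\in\Z$ the potential vanishes, so the speed there has a fixed value $r=|\xi|+O(\eps)$.

Suppose that the particle reaches $y_2=k$ with velocity $(p,v)$, $v=\sqrt{r^2-p^2}$, and phase $\theta=y_1+\omega_k$. For $(p,r)$ in a compact subset of $\{|p|<r\}$ and small $\eps$, it crosses the layer. The increments are smooth functions of $(\theta,p,r,\eps)$, and integration along the unperturbed line gives
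\[
\De p=\frac\eps v\,{\rm Im}\big(e^{{\rm i}\theta}\hat\si(p/v)\big)+O(\eps^2),\quad
\De y_1=\frac pv+O(\eps),\quad\De t=\frac1v+O(\eps).
\]
For small $\eps$, fewer than $N$ layers are met before time $t/\eps^2$. So, until $(p,r)$ leaves the compact set, each new $\theta$ is uniform and independent of the past. Conditionally on the past,
\[
\E\De p=\eps^2\beta+O(\eps^3),\qquad\E(\De p)^2=2\eps^2D+O(\eps^3),\qquad D=\frac{|\hat\si(p/v)|^2}{4v^2},
\]
for some smooth function $\beta(p,r)$.

The passage map at fixed energy is a Poincar\'e map of a Hamiltonian flow, so it preserves $d\theta dp$. Thus $\iint[g(p+\De p)-g(p)]d\theta dp=0$ for $g\in C_c^\infty(-r,r)$ and small $\eps$, where $p$ ranges over a compact interval containing ${\rm supp}\,g$ in its interior. At order $\eps^2$ this reads $\int(\beta g'+Dg'')dp=0$. Hence $\beta=\pa_pD$.

\medskip
\noindent{\it Step 4. Diffusion limit.} Let $p_s$ be the diffusion on $(-r,r)$ with generator $\pa_pD\pa_p$. We have $D>0$, and $D\leq C(r-|p|)$ because $\hat\si$ decays rapidly. Its scale function $\int dp/D$ is therefore infinite at both ends, and its speed measure is a multiple of $dp$. By the theory of one-dimensional diffusions \cite[Chapter 23]{Kal}, it never reaches $\pm r$. Moreover, from any starting point, time averages of an integrable function converge almost surely to its uniform average. The functions $p/v$ and $1/v$ are integrable, and the first is odd. Hence
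\begin{equation}\label{erg}
\frac{Y_s}{T_s}\to0\ \text{ a.s. as }s\to\infty,\qquad Y_s=\int_0^s\frac pv\,ds',\quad T_s=\int_0^s\frac{ds'}v.
\end{equation}

We use the diffusion approximation of Markov chains \cite[Sections 11.1 and 11.2]{SV}, in the following localized form. Suppose that, locally uniformly in an open set, the increments of a chain are $O(\eps)$, and their conditional means and covariances divided by $\eps^2$ converge to smooth coefficients. Suppose also that the corresponding diffusion never leaves the open set, and that the initial states converge. Then the chain, with steps of length $\eps^2$, converges in law to that diffusion on bounded intervals.

By Step 3 this applies to $(p,r,\eps^2y_1,\eps^2t)$ observed at the lines $y_2\in\Z$, and the limit is $(p_s,|\xi|,Y_s,T_s)$. The function $T_s$ is continuous and strictly increasing to infinity. So $Z_{t/\eps^2}$ converges in law to $Y_s/T_s$, evaluated at the time $s$ with $T_s=t$. These variables are uniformly bounded, and \eqref{claim} follows from \eqref{erg}.
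\end{proof}

For $d>2$ we regard $W$ and $\chi$ as independent of the remaining variables. Take disjoint unit balls $B_n$ that escape to infinity. We may assume $\de\leq1$. All potentials below then differ from $V_0$ by at most $2$, so their norms are uniformly equivalent to the norm $\|\cdot\|_0$ defined by $V_0$.

Fix $n$ and $f\in C_c^\infty(B_n)$ with $\|f\|_0=1$. Approximate $\na f$ by a field that is constant on small cubes, and cut off near their faces. This gives finitely many $\theta_k\in C_c^\infty(B_n)$ with disjoint supports, and unit vectors $e_k$, such that
\[
\Big\|\na f-\sum_k\theta_ke_k\Big\|_0\leq\frac1n .
\]
Choose $\zeta_k\in C_c^\infty(B_n;[0,1])$ with disjoint supports and $\zeta_k=1$ near ${\rm supp}\,\theta_k$. Let $O_k$ be a rotation with first row $e_k$. Apply Lemma \ref{lem.cell} with $\eta\leq\min(\de,1/n)$ so small that $\eta^2\sum_k\|\theta_k\|_0^2\leq n^{-2}$, and set
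\[
W_n=\sum_k\zeta_k(x)W(O_kx/\eps),\qquad h_n=f+\eps\sum_k\theta_k(x)\chi(O_kx/\eps,O_k\xi).
\]
Let $V=V_0+W_n+{\rm const}$ on $B_n$. Then, in $L^2(\mu)$ as $\eps\to0$, we have $h_n-f=O(\eps)$, $\SL h_n=O(\eps)$ and
\[
\ST h_n=\xi\cdot\Big(\na f-\sum_k\theta_ke_k\Big)+\sum_k\theta_k(x)\,(\xi_1+\ST_W\chi)(O_kx/\eps,O_k\xi)+O(\eps).
\]
By periodic averaging and \eqref{cell}, the squared $\|\cdot\|_0$ norm of the last sum has a limit at most $n^{-2}$. Thus, for a small $\eps=\eps_n$, we have $\|\SB h_n\|\leq C/n$ and $\|h_n\|\geq\la$, with constants independent of $n$.

The $h_n$ have disjoint supports, so $h_n/\|h_n\|\rightharpoonup0$. Lemma \ref{lem.weyl} proves (i), with the perturbation $\sum_nW_n$.

\bigskip

\noindent{\it 5.2 Case when $d=1$.} Take $\beta\in C_c^\infty((-1,1);[0,1])$ with $\beta(0)=1$. Omitting the normalizing constant, let
\[
V(x)=\frac{x^2}2+\sum_{n\geq2}n^2\beta\big(e^{3n^2}(x-n)\big).
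\]
The barriers contribute a finite amount to $\int e^V$. Hence, for $r\geq1$,
\[
\int_0^re^Vdx\leq\frac Cre^{r^2/2},\qquad\int_r^\infty e^{-V}dx\leq\frac1re^{-r^2/2}.
\]
Muckenhoupt's inequality \cite{Mu} states that
\[
\int_R^\infty|f-f(R)|^2e^{-V}dx\leq4\sup_{r>R}\Big(\int_r^\infty e^{-V}dx\int_R^re^Vdx\Big)\int_R^\infty|f'|^2e^{-V}dx.
\]
The supremum is $O(R^{-2})$, and the same is true on the negative half-line. So the embedding of $H^1(\rho)$ in $L^2(\rho)$ is the norm limit of the compact operators $f\mapsto f(\max(-R,\min(x,R)))$, and is compact.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put
\[
h_n=\mathbf1_{\{x>n\}}\,\chi\big(H-\tfrac32n^2\big).
\]
Since $V(n)=\frac32n^2$, this function vanishes near $x=n$. Thus $h_n\in C_c^\infty$ and $\ST h_n=0$. The difference $g_n=\mathbf1_{\{x>n\}}-h_n$ is supported in $\{H\geq\frac32n^2-2\}$, and $\SL h_n=-\SL g_n$. For both models it follows that
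\[
\|g_n\|^2+\|\SL h_n\|^2\leq C\iint_{\{H\geq\frac32n^2-2\}}(1+\xi^2)^2e^{-H}dxd\xi\leq Ce^{-3n^2/4}.
\]
On the other hand, $\rho(\{x>n\})\geq\la n^{-1}e^{-n^2/2}$. Hence $\|\SB h_n\|/\|h_n\|\to0$. The supports escape to infinity, and Lemma \ref{lem.weyl} proves (ii).

\bigskip

\noindent{\it 5.3 Case when momentum is conserved, $d\geq3$.} The example is a tube of varying width, in which angular momentum is trapped but mass is not. Let $n=d-1$, and write $x=(s,y)$ and $\xi=(p,v)$ in $\R\times\R^n$. Put $\Phi(s)=\sqrt{1+s^2}$.

Choose a smooth $g(s)$ with $0\leq ng\leq\Phi$ and $g',g''$ bounded, such that $\Phi+2g$ is constant on disjoint intervals $I_j=[s_j,s_j+j]$, $j\geq1$. A sum of widely separated bumps will do, the $j$-th having slope $-\Phi'/2$ on $I_j$. Define
\[
V=\Phi(s)-ng(s)+\tfrac12|z|^2+{\rm const},\qquad z=e^{g(s)}y.
\]
The $s$-marginal of $\rho$ is proportional to $e^{-\Phi}$, and \eqref{V} holds.

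\medskip
\noindent{\it Model 3.} Let $\Omega=y_1v_2-y_2v_1$ and $h_j=\psi((s-s_j)/j)\,\Omega$, where $0\neq\psi\in C_c^\infty(0,1)$. Then $\SL h_j=0$, and $\ST\Omega=0$ by rotational symmetry. So $\SB h_j=-j^{-1}\psi'((s-s_j)/j)\,p\,\Omega$. The integrals of $\Omega^2\rho M$ and $p^2\Omega^2\rho M$ over $(y,\xi)$ both equal $Ce^{-\Phi-2g}$, which is constant on $I_j$. Hence $\|\SB h_j\|/\|h_j\|=C/j$, and \eqref{E} fails by Lemma \ref{lem.weyl}.

\medskip
\noindent{\it Models 1 and 2.} We apply Lemma \ref{lem.escape}. Put
\[
\Theta_0=1+\tfrac12|z|^2,\qquad\Theta=\Theta_0+\tfrac12|\xi|^2,\qquad G=\Phi'\,(p-g'y\cdot v).
\]
Direct computation gives
\begin{gather*}
\ST\Theta=-p(\Phi'-ng'),\qquad\ST(y\cdot v)=|v|^2-|z|^2,\\
\ST G=\Phi''p^2-\Phi'^2+\Phi'g'(n-|v|^2)-(\Phi'g')'\,p\,y\cdot v.
\end{gather*}
Since $|y|\leq|z|$, we have $|G|+|\ST G|\leq C(1+|z|)(1+|\xi|^2)$. Let $0\leq\psi\leq1$ now be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a large constant $K$ set
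\[
w=w_1+\tfrac18w_2,\qquad w_1=G\,\psi(\Theta/K),\qquad w_2=\frac{y\cdot v}\Theta.
\]
Then $w$, $\na_\xi w$ and $q=-\ST w$ are bounded.

If $\Theta_0\geq2K$, then $\ST w_1=0$. Otherwise $|z|\leq2\sqrt K$, and $|\psi(\Theta/K)-\psi(\Theta_0/K)|\leq C|\xi|^2/K$. In both cases, uniformly in $x$,
\[
\lag1,-\ST w_1\rag=\psi(\Theta_0/K)(\Phi'^2-\Phi'')+O(K^{-1/2}).
\]
The term of $\ST w_2$ that contains $\ST\Theta$ is odd in $p$. Therefore
\[
\lag1,-\ST w_2\rag=\lag1,(|z|^2-|v|^2)/\Theta\rag .
\]
This is always at least $-2$, and it tends to $2$ as $|z|\to\infty$. For large $K$ it is at least $1$ when $\Theta_0\geq K$.

Choose $s_0$ such that $\Phi'^2-\Phi''\geq\frac12$ for $|s|\geq s_0$. For such $s$, the cases $\Theta_0\leq K$ and $\Theta_0>K$ both give $\lag1,q\rag\geq\frac18-O(K^{-1/2})$. For $|s|\leq s_0$ and large $|y|$ we have $\Theta_0\geq2K$, so $\lag1,q\rag\geq\frac18$. As $\ker\SL$ consists of the constants, \eqref{escape} holds for large $K$. This proves (iii) and completes the proof of Theorem \ref{thm4}. \qed

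\section{Appendix: Poincar\'e and Korn-type inequalities}

All functions in this section depend on $x$ only. The inequalities \eqref{K} below are counterparts of the zeroth-order inequalities of \cite{CDHMM}, with no assumption on $\na^2V$. They are proved by patching estimates on a Whitney-type covering, a method that is standard for irregular domains; see \cite{DRS}.

\begin{theorem}\label{thm.korn}
Assume (B) and \eqref{P}. There are $R>0$, a function $0<\ell\leq1$ with $\ell|\na V|\leq C$, and a nonnegative symmetric bilinear form $Q$ with the following properties. Put $\|f\|_-=Q(f,f)^{1/2}$, with summation over components for vectors and matrices. For compactly supported functions,
\begin{gather}
\|\pa_if\|_-+\|\ell^{-1}f\|_-+\|f\|_-\leq C\|f\|,\label{Q1}\\
\big|Q\big(\pa_i(\pa_kf_1+\ell^{-1}f_2),g\big)\big|\leq C(\|f_1\|+\|f_2\|)\|g\|.\label{Q2}
\end{gather}
For smooth compactly supported scalar $f$ and vector fields $b$,
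\begin{equation}\label{K}
\|f\|\leq C(\|\na f\|_-+\|f\|_R),\qquad\|b\|\leq C(\|\na^sb\|_-+\|b\|_R).
\end{equation}
\end{theorem}

\begin{proof}
\noindent{\it Step 1. Weighted Poincar\'e inequalities.} Let $B$ be the unit ball and $\|g\|_B=\|\mathbf1_Bg\|$. By \eqref{P}, $\|g\|\leq C(\|\na g\|+\|g\|_B)$. With (B) this gives
\[
\|mg\|\leq C_0(\|\na g\|+\|g\|_B),\qquad g\in C_c^1.
\]
Take $\eps=\min\{1/20,1/(4C_0)\}$, $K=\max\{1,C_\eps/\eps\}$ and $\ell=(m+K)^{-1}$. Then $|\na m|\leq\eps m(m+K)$, so
\[
|\na\ell|\leq\eps m\ell\leq\tfrac1{20},\qquad\ell|\na V|\leq C,\qquad m\ell\geq(1+K)^{-1}.
\]
Insert $g=\ell^kf$ with $k=1,2$. The term containing $\na\ell$ is at most $\frac12\|m\ell^kf\|$ and can be absorbed. Thus
\begin{equation}\label{wP}
\|\ell^{k-1}f\|\leq C(\|\ell^k\na f\|+\|f\|_B),\qquad k=1,2,\ f\in C_c^1.
\end{equation}

\medskip
\noindent{\it Step 2. Definition of $Q$.} Choose a maximal disjoint family of balls $B(x_j,r_j/4)$ with $r_j=\ell(x_j)$. Put $B_j=B(x_j,r_j)$ and $\rho_j=\rho(x_j)$. Since $\ell$ is $\frac1{20}$-Lipschitz, the following hold.
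\begin{itemize}
\item The balls $\frac23B_j$ cover $\R^d$, and the balls $6B_j$ have bounded overlap.
\item On $6B_j$, $\ell$ is comparable to $r_j$. Since $\ell|\na V|\leq C$, also $\rho$ is comparable to $\rho_j$.
\item If $B_j$ meets $B_k$, then $B_j\subset4B_k$.
\end{itemize}
Let $\psi_j\in C_c^\infty(B_j)$ be a partition of unity with $|\na\psi_j|\leq C/r_j$. Fix $\phi\in C_c^\infty(6B)$ equal to one on $5B$, and put $\phi_j=\phi((x-x_j)/r_j)$. Define
\[
Q(f,g)=\sum_j\rho_j\int\phi_jf\;G_j(\phi_jg)\,dx,\qquad G_j=(r_j^{-2}-\De)^{-1}.
\]
The operators $G_j^{1/2}\pa_i$ and $r_j^{-1}G_j^{1/2}$ are contractions on $L^2(dx)$. Together with $\phi_j\pa_if=\pa_i(\phi_jf)-f\pa_i\phi_j$, this gives \eqref{Q1}. Similarly,
\[
\|\pa^\alpha(\phi_jG_j(\phi_jg))\|_{L^2(dx)}\leq Cr_j^{2-|\alpha|}\|g\|_{L^2(6B_j,dx)},\qquad|\alpha|\leq2.
\]
Integration by parts and summation over $j$ give \eqref{Q2}.

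\medskip
\noindent{\it Step 3. Estimate on one ball.} We treat $b$. Let $\eta$ be a radial mollifier supported in $B$. By Newton's theorem, $\de_0-\eta=\De F$ with $F$ supported in $\overline B$, and $|\hat F(k)|\leq C(1+|k|^2)^{-1}$. We have
\[
b-\eta*b=F*\De b,\qquad\De b=2\na\cdot(\na^sb)-\na\,{\rm tr}\,\na^sb.
\]
On $4B$, one may replace $\na^sb$ by $\phi\na^sb$ inside convolutions with $F$ or $\eta$. Hence
\[
\|b-\eta*b\|_{L^2(4B)}+\|\na^s(\eta*b)\|_{L^2(4B)}\leq C\|\phi\na^sb\|_{H^{-1}(\R^d)}.
\]
The classical Korn inequality on a ball bounds the $L^2$ distance from a field to the rigid motions by the $L^2$ norm of its symmetric gradient. Applied to $\eta*b$, it shows that the distance from $b$ to the rigid motions in $L^2(4B)$ is at most $C\|\phi\na^sb\|_{H^{-1}}$.

Let $b_j=A_j(x-x_j)+\beta_j$, with $A_j$ skew-symmetric, be the orthogonal projection of $b$ onto the rigid motions in $L^2(4B_j,dx)$. Only finitely many $b_j$ are nonzero. By scaling,
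\[
\sum_je_j^2\leq C\|\na^sb\|_-^2,\qquad e_j^2:=\rho_j\int_{4B_j}|b-b_j|^2dx.
\]

\medskip
\noindent{\it Step 4. Patching.} If $B_j$ meets $B_k$, then $B_j\subset4B_j\cap4B_k$. Since $b_k-b_j$ is affine,
\[
\rho_j\int_{B_j}\big(|b_k-b_j|^2+r_j^2|A_k-A_j|^2\big)dx\leq C(e_j^2+e_k^2).
\]
Put $\tilde b=\sum_k\psi_kb_k$ and $\tilde A=\sum_k\psi_kA_k$. Then $b-\tilde b=\sum_k\psi_k(b-b_k)$, and on $B_j$,
\[
\na\tilde b-\tilde A=\sum_k(b_k-b_j)\otimes\na\psi_k,\qquad\na\tilde A=\sum_k(A_k-A_j)\otimes\na\psi_k.
\]
It follows that
\[
\|b-\tilde b\|+\|\ell(\na\tilde b-\tilde A)\|+\|\ell^2\na\tilde A\|\leq C\|\na^sb\|_-.
\]
Only finitely many $B_j$ meet $B$, and for these $4B_j\subset6B$. So $\|\tilde b\|_B+\|\tilde A\|_B\leq C\|b\|_R$ with $R=6$.

Now \eqref{wP} with $k=2$ bounds $\|\ell\tilde A\|$, and hence $\|\ell\na\tilde b\|$, by $C(\|\na^sb\|_-+\|b\|_R)$. Then \eqref{wP} with $k=1$ bounds $\|\tilde b\|$ in the same way. This proves the second inequality in \eqref{K}.

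For the first inequality, repeat Steps 3 and 4 with $\De f=\na\cdot\na f$, with constants in place of rigid motions, and with the Poincar\'e inequality on a ball in place of Korn's. In that case $\tilde A=0$.
\end{proof}

\end{document}
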